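\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}

\newtheorem{teor}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}

\title{Torsion primes of rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
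\maketitle

\begin{center}
\parbox{3.2in}{\small {\it Contents}\\
0.\,Introduction 1.\,Preliminaries 2.\,Boundedness 3.\,Large primes
4.\,Jacobian threefolds 5.\,Elliptic pencils on K3 sections
6.\,Higher degrees\\
{\it Appendix}\, A.\,Examples and comments\\ {\it References}}
\end{center}

\setcounter{section}{-1}
\section{Introduction}

The unramified cohomology groups
$$H^i_{nr}(X,\Z/p)=H^0(X,\cH^i(\Z/p))$$
of a smooth projective complex variety vanish for $i>0$ if $X$ is
rational, but need not vanish if $X$ is rationally connected. In
dimension three the prime $2$ occurs by Artin and Mumford \cite{AM},
and the prime $3$ by Dolgachev and Gross \cite{DG}. Every prime occurs
if the dimension may grow with it (see \cite{As}, \cite{S2}); the
classes of degree $i$ and order $p$ of \cite[Theorem 1.4]{S2} live in
dimension at least $i+p-1$. Asok asked whether fixing the dimension
restricts the primes that can occur, and which primes occur for
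threefolds \cite[Questions 4.5 and 4.9]{As}.

We answer the first question. There is an integer $N(n)>0$ such that
every smooth projective rationally connected $n$-fold, over any field
of characteristic zero, has a decomposition
$$N(n)\,\Delta_X=z\times X+Z$$
with $z$ a zero-cycle and $Z$ supported over a proper closed subset of
the second factor (Theorem~1). Over $\C$ this one integer kills all
unramified cohomology of positive degree. So only finitely many primes
occur in each dimension.

For a smooth Fano hypersurface of dimension $n$ the integer $(n+1)!$
would do (see \cite{CL}). In general much larger primes are needed. If
$s_1,s_2,\dots=2,3,7,43,\dots$ is Sylvester's sequence, which grows
doubly exponentially, then for $n\geq3$
$$\prod_{p\leq s_n}p\quad\text{divides}\quad N(n)$$
(Theorem~2).

As to the second question, we construct smooth projective unirational
threefolds $J$ with
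$$\Z/p\subset H^3(J,\Z),\qquad p=5,\ 7,\ 11$$
(Theorem~3). We know of no earlier rationally connected threefold with
such torsion for a prime $p>3$. Thus the primes occurring for
threefolds form a finite set containing $2,3,5,7,11$. We do not
determine this set exactly. From the same examples we get rationally
connected $n$-folds with
$$H^i_{nr}(X,\Z/p)\neq0,\qquad p=3,5,7,11,$$
for any $2\leq i\leq n-1$ (Theorem~4). This range was obtained for
$p=2$ by Schreieder \cite{S1}. In particular the integral Hodge
conjecture fails at each of these primes on a rationally connected
fourfold.

Theorem~1 rests on the minimal model program and on Birkar's
boundedness theorem \cite{Bi}, combined as in the work of Prokhorov and
Shramov on the Jordan property \cite{PS}. Theorem~2 uses the
differential forms on inseparable covers of Koll\'ar \cite{Ko1}, in the
manner of Totaro \cite{To} and Chatzistamatiou--Levine \cite{CL}. Okada
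\cite{Ok} applied that method to weighted threefolds, and Sylvester's
sequence is a known source of extreme weighted hypersurfaces (cf.
\cite{ETW}). The idea of taking the Jacobian of a genus one fibration
to produce a Brauer class is that of \cite{DG}. What Theorem~3 adds is
a supply of suitable fibrations of index $5$, $7$ and $11$, on blow-ups
of Fano threefolds of genus $8$ and $12$. The Appendix answers a
further question of Asok, on cubic surfaces.

\section{Preliminaries}

Varieties are geometrically integral. In characteristic zero a variety
is called rationally connected if a smooth projective model of it is so
over the algebraic closure. We use three standard theorems. Rational
connectedness is invariant under smooth projective deformations
\cite[IV.3.11]{Ko2}. A fibration with rationally connected base and
general fibre is rationally connected \cite{GHS}. Fano varieties with
klt singularities are rationally connected \cite{Zh}.

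\subsection{Torsion order}

Let $X$ be a proper variety over a field $k$, and let
$\delta_X\in\CH_0(X_{k(X)})$ be the class of its generic point. The
{\it torsion order} $\Tor(X)$ is the order of $\delta_X$ modulo the
image of $\CH_0(X)$. Equivalently, it is the least $N>0$ for which
\begin{equation}\label{dec}
N\Delta_X=z\times X+Z
\end{equation}
in the Chow group of $X\times X$, with $Z$ supported on $X\times D$ for
a proper closed subset $D$. We recall the following facts (see
\cite{CL}).

\begin{description}
\item[T1] $\Tor(X_L)$ divides $\Tor(X)$ for every extension $L/k$. If
$X'\to X$ is proper and birational then $\Tor(X)$ divides $\Tor(X')$.
For smooth projective varieties $\Tor$ is a stable birational
invariant.
\item[T2] If $X$ is smooth and projective, (\ref{dec}) gives
$Nw=\deg(w)\,z_L$ for all $w\in\CH_0(X_L)$. If $X$ is moreover
rationally connected then $\Tor(X)$ is finite.
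\item[T3] \cite[Lemma 1.5]{CL} Consider a flat proper family of
varieties over a regular local ring with fraction field of
characteristic zero. The torsion order of the special fibre divides
that of the generic fibre. The same holds for the geometric fibres.
\end{description}

For any variety $X$ in characteristic zero, we write $\tau(X)$ for the
torsion order of a smooth projective model.

\subsection{$\cH$-cohomology}\label{hcoh}

Let $X$ be smooth and projective over $\C$. For an abelian group $A$,
let $\cH^q(A)$ be the Zariski sheaf associated with $U\mapsto
H^q(U,A)$. For $A=\Z/p$ its global sections are the classes in
$H^q(\C(X),\Z/p)$ with zero residue at all divisorial valuations
\cite{BO}. The groups $H^a(X,\cH^q(A))$ have products with cycle
classes, Gysin maps and a projection formula \cite[\S\S4--6]{BV}, so
Chow correspondences act on them (see also the appendix of \cite{CTV}).
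The next lemma is the standard consequence (cf. \cite[\S3]{CTV}).

\begin{lemma}\label{kills}
Let $n=\dim X\geq2$ and suppose that $N=\Tor(X)$ is finite. Then $N$
kills $H^0(X,\cH^q(A))$ for $q>0$, and $H^a(X,\cH^n(A))$ for $a<n$. It
also kills $H^{2n-2}(X,\Z)$ modulo algebraic classes, and the Griffiths
group of $1$-cycles.
\end{lemma}

\begin{proof}
The term $z\times X$ of (\ref{dec}) acts through a point, hence
trivially on these groups. Each component of $Z$ lifts to $X\times D'$,
where $D'$ is a resolution of its image in the second factor. Let
$c\geq1$ be the codimension of that image. In one direction the
component acts on $H^0(X,\cH^q)$ through $H^{-c}(D',\cH^{q-c})=0$. In
the other direction it acts through restriction to $D'$. There
$\cH^n=0$, all classes of degree $2n-2$ are algebraic, and
homologically trivial cycles of codimension $n-1$ are algebraically
trivial.
\end{proof}

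If $X$ is rationally connected then $\Br(X)=H^3(X,\Z)_{tors}$, and its
$p$-torsion is $H^2_{nr}(X,\Z/p)$. Moreover $H^3_{nr}(X,\Q/\Z)$ is the
group of integral Hodge classes of degree $4$ modulo algebraic classes,
and its $p$-torsion is $H^3_{nr}(X,\Z/p)$ \cite{CTV}.

\section{Boundedness}

\begin{teor}[Boundedness]
For each $n$ there is a positive integer divisible by $\tau(X)$ for
every rationally connected variety $X$ of dimension $n$ over every
field of characteristic zero.
\end{teor}

We write $N(n)$ for the least such integer. From T2 and \S\ref{hcoh} we
obtain:

\begin{cor}
Let $X$ be smooth, projective and rationally connected of dimension
$n\geq2$ over a field $k$ of characteristic zero. Then $X$ has a
zero-cycle of degree $N(n)$, and $N(n)$ kills the degree zero part of
$\CH_0(X_L)$ for all $L/k$. For $k=\C$ it kills the groups of
Lemma~\ref{kills}, the Brauer group, and the defect of the integral
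Hodge conjecture in degree $4$. In particular $H^i_{nr}(X,\Z/p)=0$ for
all $i>0$ and all primes $p$ not dividing $N(n)$.
\end{cor}

\subsection{Fibrations}

\begin{lemma}\label{fib}
Let $f:X\to B$ be a dominant morphism of varieties over a field $k$ of
characteristic zero, whose generic fibre $F$ is a variety over $k(B)$.
Then $\tau(X)$ divides $\tau(F)\,\tau(B)$.
\end{lemma}

\begin{proof}
We may assume that $X$ and $B$ are smooth and projective, so that $F$
is too, and that $a=\tau(F)$ and $c=\tau(B)$ are finite. Put $K=k(B)$
and $L=k(X)=K(F)$. Choose zero-cycles $z$ on $F$ and $w$ on $B$ with
$$a\,\delta_F=z_L\ \text{ in }\CH_0(F_L),\qquad
c\,\delta_B=w_K\ \text{ in }\CH_0(B_K).$$
Let $b\in B(L)$ be the base change of $\delta_B$ to $L$. The fibre of
$X_L\to B_L$ over $b$ is $F_L$, and its inclusion in $X_L$ sends
$\delta_F$ to $\delta_X$.

Let $\Gamma$ be the closure of $z$ in $B\times X$. It is finite and
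flat over a dense open subset of $B$. As $b$ lies over the generic
point of $B$, the inclusion sends $z_L$ to $\Gamma_*(b)$. Therefore
$$ac\,\delta_X=\Gamma_*(c\,b)=\Gamma_*(w_L)=(\Gamma_*w)_L.\qedhere$$
\end{proof}

\subsection{Fano varieties}

\begin{lemma}\label{fam}
Let $\cF\to T$ be flat and projective, with $T$ of finite type over
$\Q$. There is a positive integer divisible by $\tau(\cF_t)$ for every
point $t\in T$ whose fibre is a rationally connected variety over
$\kappa(t)$.
\end{lemma}

\begin{proof}
By noetherian induction we may assume that $T$ is integral and that
these points are dense, and we may replace $T$ by a dense open subset.
The generic fibre is then a variety. Resolve it and spread out. After
shrinking, $T$ is regular and there is a smooth projective family
$\cY\to T$ with a morphism to $\cF$ that is birational on each fibre.
Some fibre of $\cY$ is rationally connected, so the generic fibre
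$\cY_\eta$ is too. By T2 and T3, $\Tor(\cY_\eta)$ is finite and is
divisible by every $\Tor(\cY_t)=\tau(\cF_t)$.
\end{proof}

\begin{lemma}\label{fano}
For each $r$ there is a positive integer $\Phi(r)$ divisible by
$\tau(F)$ for every terminal Fano variety $F$ of dimension $r$ over
every field $K$ of characteristic zero.
\end{lemma}

\begin{proof}
Terminal complex Fano varieties of dimension $r$ form a bounded family
\cite[Theorem 1.1]{Bi}. Hence there is an integer $m$, depending only
on $r$, such that $-mK_F$ is a very ample Cartier divisor, and its
Hilbert polynomial lies in a finite set depending only on $r$. These
properties are insensitive to field extension, so by the Lefschetz
principle they hold over $K$. The anticanonical class is defined over
$K$. Thus $F$ is the fibre of the universal family at a $K$-point of a
fixed finite union of Hilbert schemes over $\Q$. Since $F$ is
rationally connected, Lemma~\ref{fam} and T1 apply.
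\end{proof}

\subsection{Proof of the Boundedness Theorem}

We use induction on $n$, with $N(0)=1$. Let $X$ be smooth, projective
and rationally connected of dimension $n>0$. Then $K_X$ is not
pseudo-effective. By \cite[Corollary 1.3.3]{BCHM}, $X$ is birational to
a terminal variety with a contraction $X'\to B$ such that $\dim B<n$
and $-K_{X'}$ is relatively ample. This holds over any field of
characteristic zero (see \cite{Pr}). The generic fibre is a terminal
Fano variety over $k(B)$, of some dimension $r\geq1$. The base is
rationally connected of dimension $n-r$. By Lemmas~\ref{fib} and
\ref{fano}, $\tau(X)$ divides $\Phi(r)N(n-r)$. Take the least common
multiple over $1\leq r\leq n$.\qed

\section{Large primes}

Let $s_1=2$ and $s_{i+1}=s_1\cdots s_i+1$. These integers are pairwise
coprime, and $s_n>2^{2^{n-2}}$ for $n\geq2$. Also
$$\frac1{s_1}+\dots+\frac1{s_r}=1-\frac1{s_1\cdots s_r}.$$

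\begin{teor}[Large primes]
Let $n\geq3$ and let $p\leq s_n$ be a prime. There is a smooth
projective rationally connected complex $n$-fold whose torsion order is
divisible by $p$.
\end{teor}

The examples degenerate to singular varieties in characteristic $p$.
The following criterion spares us a resolution.

\subsection{A valuative criterion}

Let $k$ be algebraically closed of characteristic $p$. Differentials
are taken over $k$.

\begin{lemma}\label{crit}
Let $X_0$ be a proper $k$-variety, $U$ a smooth dense open subset, and
$0\neq\omega\in H^0(U,\Omega^q)$ with $q>0$. Assume the following.
\begin{description}
\item[$(*)$] Let $\cO$ be a discrete valuation ring essentially of
finite type over $k$, with residue field $\kappa$. If $g:\Spec\cO\to
X_0$ sends the generic point into $U$ and the closed point outside $U$,
then $g^*\omega$ lies in the kernel of $\Omega^q_{\cO}\to
\Omega^q_\kappa$.
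\end{description}
Then $\Tor(X_0)$ is infinite or divisible by $p$.
\end{lemma}

\begin{proof}
We use that $\Omega^q$ is a presheaf with transfers on smooth
$k$-schemes \cite[Theorem A.6.2]{KSY}. Let $L=k(X_0)$. For a closed
point $x$ of $(X_0)_L$ put
$$\langle x\rangle=\Tr_{\kappa(x)/L}\,\omega(x)\in\Omega^q_L$$
if $x\in U_L$, and $\langle x\rangle=0$ otherwise.

This respects rational equivalence. Indeed, let $C$ be the
normalization of an integral curve in $(X_0)_L$ that meets $U_L$; other
curves contribute nothing. By $(*)$, the pull-back $\omega_C$ is
regular on $C$ and has value zero at the points not mapping to $U_L$.
For a finite map $\varphi:C\to\PP^1_L$, the transfer of $\omega_C$ lies
in $H^0(\PP^1_L,\Omega^q)=\Omega^q_L$. Its values at $0$ and $\infty$
are therefore equal. By functoriality of transfers their difference is
$\langle{\rm div}\,\varphi\rangle$.

Now $\langle\delta_{X_0}\rangle=\omega\neq0$, whereas points defined
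over $k$ give zero because $\Omega^q_k=0$. So $\Tor(X_0)$, if finite,
kills a nonzero element of an $L$-vector space.
\end{proof}

Let $\nu$ be the valuation of $\cO$, $\pi$ a uniformizer, and
$\Omega^q(\log)$ the $q$-th exterior power of
$\Omega^1_{\cO}+\cO\,d\pi/\pi$. The kernel in $(*)$ is
$\pi\,\Omega^q(\log)$. For every $h$ in the fraction field of $\cO$ we
have
\begin{equation}\label{log}
dh\in h\,\Omega^1(\log).
\end{equation}

\subsection{Proof of the Large Primes Theorem}

For $p=2,3$ use the threefolds of \cite{AM} and of Theorem~3, together
with Lemma~\ref{kills}. Let $p\geq5$, and choose $r$ with $s_r<p\leq
s_{r+1}$. Then $r\geq2$, and $m=r+1$ is at most $n$. It suffices to
find an example of dimension $m$, since we can multiply it by a
projective space.\\[2pt]

{\it Step 1. (The hypersurface.)} Put $M=s_1\cdots s_r$, $d=pM$ and
$a_i=d/s_i$, so that $d-\sum a_i=p$. Consider the hypersurfaces
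$$y^p=f(u,v,x_1,\dots,x_r)\quad\text{in}\quad
\PP(1,1,a_1,\dots,a_r,M)$$
with $\deg f=d$. In characteristic zero a general one is quasi-smooth,
as the Fermat one is. It has quotient singularities, and its nontrivial
stabilizers lie in $u=v=0$, which has codimension two. Its canonical
sheaf is thus $\cO(p-M-2)$. Since $p\leq M+1$ it is a klt Fano variety,
hence rationally connected.

Let $k=\overline{\mathbf F}_p$, and let $X_0$ be the hypersurface given
by a general $\bar f$ over $k$. Lift $\bar f$ to the Witt vectors of
$k$ so that the generic fibre is quasi-smooth; this is possible because
the lifts are Zariski dense. Let $X$ be the geometric generic fibre.
Its ground field is isomorphic to $\C$. The special fibre $X_0$ is
integral, since $\bar f$ is not a $p$-th power. By T1 and T3,
$\Tor(X_0)$ divides $\tau(X)$. It remains to apply Lemma~\ref{crit} to
$X_0$.\\[2pt]

{\it Step 2. (The form.)} On the chart $u\neq0$ the equation is
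$\eta^p=F(t,\xi_1,\dots,\xi_r)$, where $t=v/u$ and $\xi_i=x_i/u^{a_i}$.
Here $F$ is a general polynomial of weighted degree at most $d$. Such
polynomials include all quadratic ones, so they generate the $2$-jets
at each point. Having a degenerate critical point at a given point
therefore imposes $m+1$ conditions. Hence all critical points of $F$
are nondegenerate.

Write $z_1,\dots,z_m$ for $t,\xi_1,\dots,\xi_r$. On $X_0$ we have
$dF=0$, so
$$\omega=(-1)^j\,
\frac{dz_1\wedge\dots\wedge\widehat{dz_j}\wedge\dots\wedge dz_m}
{\partial F/\partial z_j}$$
does not depend on $j$. It is a nonzero form, regular away from the
critical points.

The chart $v\neq0$ has coordinates $t'=1/t$ and
$\xi_i'=\xi_i/t^{a_i}$, equation $F'=t^{-d}F$, and an analogous form
$\omega'$. We have $dF'=t^{-d}dF$ because $p$ divides $d$. Comparing
volume forms gives
$$\omega=-t'^{\,d-2-\sum a_i}\,\omega'=-t'^{\,p-2}\,\omega'.$$
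So $\omega$ is regular on the smooth open set $U$ obtained from the two
charts by removing the points over the critical points.\\[2pt]

{\it Step 3. (Condition $(*)$.)} Either $t$ or $t'$ pulls back to an
element of $\cO$. By the last formula, the second case reduces to the
same estimate for $\omega'$. We may thus assume $\nu(t)\geq0$.

Suppose first that all $\nu(\xi_i)\geq0$. Then the closed point maps
over a critical point. Centre the $z_j$ at that point and put
$a=\min\nu(z_j)\geq1$. By nondegeneracy the partial derivatives of $F$
generate the maximal ideal, so $\nu(\partial F/\partial z_j)=a$ for
some $j$. By (\ref{log}), $g^*\omega\in\pi^{(m-2)a}\Omega^{m-1}(\log)$,
and $m\geq3$.

Otherwise $c=\min\nu(\xi_i)/a_i$ is negative; say it is attained at
$i=j$. As the $s_i$ are pairwise coprime, the only monomials of degree
$d$ in the $\xi_i$ are the $\xi_i^{s_i}$. Their coefficients in $F$ are
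nonzero, and every other monomial of $F$ has valuation greater than
$cd$. Since $s_j<p$, it follows that
$\nu(\xi_j\,\partial F/\partial\xi_j)=cd$. By (\ref{log}),
$g^*\omega\in\pi^{b}\Omega^{m-1}(\log)$ with
$$b\geq\sum_i\nu(\xi_i)-cd\geq c\Big(\sum_ia_i-d\Big)=-cp>0.$$
This proves $(*)$ and the theorem.\qed

\section{Jacobian threefolds}

From now on we work over $\C$.

\begin{teor}[Threefolds]
Let $p\in\{3,5,7,11\}$. There is a smooth projective unirational
threefold $J$ with a class $\alpha\in\Br(J)=H^3(J,\Z)_{tors}$ of order
$p$. Moreover $J$ has a birational involution sending $\alpha$ to
$-\alpha$.
\end{teor}

\subsection{Fano threefolds with a K3 section}

By a {\it prime Fano threefold of genus} $g$ we mean a smooth
projective threefold $Y$ with $\Pic Y=\Z H$, where $H=-K_Y$ is very
ample and $H^3=2g-2$. A line on $Y$ has normal bundle
$\cO\oplus\cO(-1)$ or $\cO(1)\oplus\cO(-2)$, and is called {\it
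special} in the second case. Having no special line is an open
condition in families. It holds for a general $Y$ of each genus
\cite[Theorem 4.2.7]{IP}. For $g=4,8,12$ the threefold $Y$ is
unirational (see \cite{IP}).

\begin{defi}
A {\it pair of type} $(g,d)$ consists of a prime Fano threefold $Y$ of
genus $g$ without special lines and a smooth surface $S\in|H|$ such
that
$$\Pic S=\Z H\oplus\Z e,\qquad e^2=0,\qquad H\cdot e=d.$$
\end{defi}

\begin{prop}\label{exist}
There are pairs of each of the types
\begin{equation}\label{list}
(4,3),\quad(8,5),\quad(12,7),\quad(12,8),\quad(12,9),\quad(12,10),
\quad(12,11).
\end{equation}
\end{prop}

We prove this in \S\ref{pencils}. For these types $\Pic S$ has no class
of square $-2$. Indeed,
$$(aH+be)^2=2a\big((g-1)a+db\big)=-2$$
forces $a=\pm1$ and then $d\mid g$. Hence every class of nonnegative
square and positive degree on the K3 surface $S$ is base point free
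\cite{SD}. If the class is primitive, its general member is smooth and
irreducible. In particular $|e|$ is a genus one pencil all of whose
members are integral. The class $H-e$ is primitive of square
$2g-2-2d\geq0$, so the same remarks apply to it.

\subsection{A genus one fibration}

Fix a pair of type $(g,p)$ from (\ref{list}) with $p$ prime, and a
smooth irreducible curve $C\in|H-e|$. Let $\sigma:X\to Y$ be the
blow-up of $C$, with exceptional divisor $D$. We identify $S$ with its
strict transform. Then $S\in|-K_X|=|H-D|$ and $-K_X|_S=e$. Restriction
$\Pic X\to\Pic S$ is an isomorphism.

\begin{lemma}\label{fibr}
The system $|-K_X|$ defines a flat morphism $f:X\to\PP^2$ with the
following properties.
\begin{description}
\item[{\it (i)}] The generic fibre is a smooth curve of genus one, and
the degrees of its divisors are exactly the multiples of $p$.
\item[{\it (ii)}] Outside finitely many closed points the fibres are
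geometrically integral.
\item[{\it (iii)}] Every closed fibre has a component whose
multiplicity is prime to $p$.
\end{description}
\end{lemma}

\begin{proof}
Since $H^1(X,\cO_X)=0$, the sections of $e$ lift to $X$. So $|-K_X|$ is
a base point free net. The surface $S$ is the inverse image of a line
$\ell$, and $f|_S$ is the pencil $|e|$. A divisor contracted to a point
would be disjoint from $S$, which contradicts the injectivity of $\Pic
X\to\Pic S$. Thus $f$ is equidimensional, hence flat. The locus of
fibres that are not geometrically integral is closed and misses $\ell$,
so it is finite. This proves {\it (ii)}. The generators $H$ and $K_X$
of $\Pic X$ have degrees $p$ and $0$ on the fibres, which gives {\it
(i)}.

The curves of $H$-degree zero are the fibres of $D\to C$. They have
anticanonical degree one, so they are not contained in fibres of $f$.
If {\it (iii)} fails for a fibre $Z$, its cycle is therefore $p\Lambda$
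with $H\cdot\Lambda=1$. The curve $\Lambda$ maps isomorphically onto a
line of $Y$. This line is not $C$, which has positive genus. The
differential of $\sigma$ then gives an injection
$$N_{\Lambda/X}\hookrightarrow\cO\oplus\cO(-1).$$
Consequently $I/I^2$ is globally generated, where $I$ is the ideal of
$\Lambda$. Each sheaf $I^j\cO_Z/I^{j+1}\cO_Z$ is a quotient of ${\rm
Sym}^j(I/I^2)$. It is thus globally generated on $\Lambda\cong\PP^1$
and has nonnegative Euler characteristic. Summing over $j$ gives
$\chi(\cO_Z)\geq\chi(\cO_\Lambda)=1$. But $\chi(\cO_Z)=0$ by flatness.
\end{proof}

\subsection{Proof of the Threefolds Theorem}

Let $F=\C(\PP^2)$, let $A$ be the Jacobian of the generic fibre $X_F$,
and let $J$ be a smooth projective model of the field $F(A)$. The map
$X_F\to A$, $x\mapsto[\,px-H\,]$, is finite of degree $p^2$. So $Y$
dominates $J$, and $J$ is unirational.

The Hochschild--Serre spectral sequence gives an isomorphism
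$$\ker\big(0^*:\Br(A)\to\Br(F)\big)\cong H^1(F,A),$$
compatible with extensions of $F$ and with the automorphism $-1$ of
$A$. Let $\alpha$ correspond to the torsor $X_F$. It has order $p$ by
Lemma~\ref{fibr}{\it (i)}, and $-1$ sends it to $-\alpha$. Since
$\Br(A)$ injects into $\Br(F(A))$, it remains to show that $\alpha$ is
unramified at every divisorial valuation $v$ of $\C(J)$. We distinguish
cases by the centre of $v$ on $\PP^2$. If the centre is the generic
point, this holds because $\alpha\in\Br(A)$.\\[2pt]

{\it Case 1. (The centre is a closed point $b$.)} Let $F_b$ be the
fraction field of the henselization of $\cO_{\PP^2,b}$. Take a
component of the fibre over $b$ whose multiplicity $\mu$ is prime to
$p$, and a smooth surface meeting it transversally at a general point
$x$. The henselization of this surface at $x$ is finite and flat of
degree $\mu$ over that of $\cO_{\PP^2,b}$. Hence $X_F$ has a point over
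an extension of $F_b$ of degree $\mu$. As $\alpha$ is $p$-torsion, it
vanishes on $A_{F_b}$. The henselization of $\C(J)$ at $v$ contains
$F_b$, so $\alpha$ vanishes there and has zero residue.\\[2pt]

{\it Case 2. (The centre is a curve.)} Let $R$ be the local ring of
$\PP^2$ along the curve, with residue field $\kappa$ and uniformizer
$\pi$. Let $\cA$ be the minimal regular model of $A$ over $R$. By
Lemma~\ref{fibr}{\it (ii)}, $X$ has a section over the strict
henselization $R^{sh}$. Then $X_{R^{sh}}$ is a regular model of $A$
with integral special fibre, so it is isomorphic to $\cA_{R^{sh}}$.
Thus the special fibre $\cA_\kappa$ is geometrically integral.

The class $\alpha$ vanishes over the fraction field of $R^{sh}$. Its
residue along $\cA_\kappa$ therefore dies over $\bar\kappa$, and so
comes from a class $\chi\in H^1(\kappa,\Z/p)$. Choose a unit $u\in R$
such that the symbol $\rho=(u,\pi)\in\Br(F)$ has residue $\chi$. By
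purity, $\alpha-\rho\in\Br(\cA)$. Pulling back along the zero section
gives $\rho\in\Br(R)$, that is, $\chi=0$. Hence $\alpha\in\Br(\cA)$.
The valuation $v$ has a centre on $\cA$, so $\alpha$ is unramified at
$v$.\qed

\section{Elliptic pencils on K3 sections}\label{pencils}

We now prove Proposition~\ref{exist}. We start from a rank two bundle
and raise the degree one line at a time. Lines are used in a similar
way in \cite{BF} and \cite{CFK} to construct bundles and elliptic
curves. Here we must also control a K3 section through the curve.

We shall use that a K3 surface with a base point free birational system
$|H|$ has no class of square zero and degree one. Such a class would
move, by Riemann--Roch, and the surface would be covered by rational
curves.

\subsection{Deformation}

The next lemma is a version of the deformation theory of \cite{Be} that
allows Du Val singularities.

\begin{lemma}\label{def}
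Let $(g,d)$ be in the list (\ref{list}). Let $Y$ be a prime Fano
threefold of genus $g$ without special lines, and $S_0\in|H|$ a surface
with at most Du Val singularities. Suppose that the minimal resolution
$\tilde S$ of $S_0$ has a primitive class $e$ with $e^2=0$ and $H\cdot
e=d$. Then there is a pair of type $(g,d)$.
\end{lemma}

\begin{proof}
{\it Step 1. (The lattice is saturated.)} Let $L$ be the saturation of
$\Z H+\Z e$ in $\Pic\tilde S$, and let $k$ be the index. Write $L=\Z
e\oplus\Z y$ with $H=ky+je$. Then
$$d=k\,(y\cdot e),\qquad g-1=k^2y^2/2+jd,$$
so $k$ divides both $d$ and $g-1$. If $k>1$ then $k=d=g-1$ is $3$ or
$11$, and $L$ is a hyperbolic plane. In an isotropic basis the two
coordinates of $H$ have product $g-1$, which is prime. This gives an
isotropic class of degree one, a contradiction. So $k=1$.

{\it Step 2. (Deforming the surface.)} The locus where $L$ stays
algebraic in the local deformation space of $\tilde S$ is smooth of
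dimension $18$, and its very general point has Picard group $L$ (see
\cite{Hu}). Since $H$ is nef and big, its positive multiples have no
higher cohomology. The projective models therefore form a flat family
$S_t\subset\PP^g$ with central fibre $S_0$. For very general $t$ there
is no class of square $-2$, so $S_t$ is smooth with Picard group $L$.

{\it Step 3. (Deforming the threefold.)} Let $N$ be the normal bundle
of $Y$ in $\PP=\PP^{g+1}$. The Euler sequence gives
$H^1(Y,T_{\PP}(-1)|_Y)=0$. Hence $H^1(Y,N(-1))$ is the kernel of
$$H^2(Y,T_Y(-1))\to H^2(Y,T_{\PP}(-1)|_Y).$$
The Serre dual of this map is $H^1(Y,\Omega^1_{\PP}|_Y)\to
H^1(Y,\Omega^1_Y)$. It is onto, because the target is spanned by the
class of $H$. So $H^1(Y,N(-1))=0$.

Therefore $H^0(N)\to H^0(N|_{S_0})$ is surjective and $H^1(N)\to
H^1(N|_{S_0})$ is injective. It follows that the morphism of Hilbert
schemes $Y'\mapsto Y'\cap\PP^g$ is smooth at $Y$. Thus $S_t$ is a
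hyperplane section of a small deformation $Y_t$ of $Y$. This $Y_t$ is
again a prime Fano threefold without special lines.
\end{proof}

\subsection{Adding a line}

\begin{lemma}\label{line}
Let $7\leq d\leq10$. If there is a pair of type $(12,d)$, there is one
of type $(12,d+1)$.
\end{lemma}

\begin{proof}
Let $(Y,S)$ be of type $(12,d)$. This time we blow up a smooth curve
$E\in|e|$. Call the result $Y_1$ and the exceptional divisor $D$.

{\it Step 1. (The anticanonical model.)} We have $-K_{Y_1}|_S=H-e$,
which is ample and base point free of square $22-2d>0$. As in
Lemma~\ref{fibr}, $|-K_{Y_1}|$ is base point free. Let
$\varphi:Y_1\to\bar Y$ be the birational morphism to the anticanonical
model. Every contracted curve is disjoint from $S$. Since $\Pic
Y_1\to\Pic S$ is injective, no divisor is contracted. Hence $\bar Y$
has Gorenstein terminal singularities. These are isolated compound Du
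Val points \cite[Corollary 5.38]{KM}.

The lines on $Y$ sweep out an ample divisor (see \cite[\S4.2]{IP}), so
some line meets $E$. Its strict transform $\Lambda$ satisfies
$0\leq-K_{Y_1}\cdot\Lambda=1-D\cdot\Lambda$ and $D\cdot\Lambda\geq1$.
Thus $D\cdot\Lambda=1$, and $\varphi$ contracts $\Lambda$ to a singular
point $P$.

{\it Step 2. (A general $\bar S\in|-K_{\bar Y}|$ through $P$ is Du
Val.)} Let $d\leq9$. The primitive isotropic classes of $\Pic S$ are
$\pm e$ and $\pm(dH-11e)$. Their degrees against $H-e$ are $\pm d$ and
$\pm d(11-d)$, never $\pm1$ or $\pm2$. Also $H-e$ is primitive of
square at least $4$. By \cite[Theorems 5.2 and 6.1]{SD}, its section
ring is generated in degree one. By Kawamata--Viehweg vanishing, this
ring is the quotient of the anticanonical ring of $Y_1$ by the equation
of $S$. So $-K_{\bar Y}$ is very ample. The claim follows from
Bertini's theorem and the compound Du Val property.

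Let $d=10$. Then $\bar Y$ is a double cover of $\PP^3$, and $P$ is the
only point of its fibre. Near $P$ it is given by $w^2=G(x,y,z)$ with
${\rm mult}\,G\geq2$. The surface $\bar S$ is the inverse image of a
general plane $\Pi$ through the origin. It is smooth away from $P$, so
the curve $G|_\Pi=0$ is reduced. We must show that this curve has a
simple singularity.

At a terminal hypersurface point, the sum of the weights of the
coordinates exceeds the weighted order of the equation by more than one
\cite[(4.6)]{Re}. The weights $(2,1,1,1)$ on $(w,x,y,z)$ show that
${\rm mult}\,G\leq3$. If the multiplicity is $2$, the curve is of type
$A$. If it is $3$ and the cubic term is not a cube, the curve is of
type $D$. In the remaining case, up to a unit and a change of
coordinates,
$$G=x^3+x\,a(y,z)+b(y,z),\qquad\ord a\geq3,\quad\ord b\geq4.$$
The weights $(3,2,1,1)$ show that $\ord a=3$ or $\ord b\leq5$. The
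curve is then of type $E_6$, $E_7$ or $E_8$.

{\it Step 3. (The new class.)} Let $S_1=\varphi^{-1}(\bar S)$, and let
$S_0\in|H|$ be its image in $Y$. The pair $(\bar Y,\bar S)$ is plt by
inversion of adjunction. The pairs $(Y_1,S_1)$ and $(Y,S_0)$ are
crepant to it, so they are plt too. Hence $S_1$ and $S_0$ are normal
with Du Val singularities \cite[5.50 and 5.51]{KM}. They have the same
minimal resolution $\tilde S$.

Let $\delta\in\Pic\tilde S$ be the pull-back of $D$. Since $S_1$ and
$S$ are linearly equivalent on $Y_1$, we have $\delta^2=0$ and
$H\cdot\delta=d$. The surface $S_1$ contains $\Lambda$. Its strict
transform $\lambda$ is a smooth rational curve on $\tilde S$, with
$$\lambda^2=-2,\qquad H\cdot\lambda=1,\qquad\delta\cdot\lambda=1.$$
The class $\delta+\lambda$ has square zero and degree $d+1$. It is
primitive, because $(\delta+\lambda)\cdot\lambda=-1$. Now apply
Lemma~\ref{def}.
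\end{proof}

\subsection{Proof of Proposition~\ref{exist}}

Let $Y$ be a general prime Fano threefold of genus $g=4$, $8$ or $12$.
It carries a globally generated rank two bundle $V$ with $c_1(V)=H$ and
$c_2(V)\cdot H=g/2+1$. For $g=4$ this is a spinor bundle of the quadric
containing $Y$. For $g=8$ it is the restriction of the dual
tautological bundle on ${\rm Gr}(2,6)$. For $g=12$ it is Mukai's bundle
(see \cite[Appendix B]{KPS}).

Two general sections of $V$ have no common zero, and they are dependent
along a smooth surface $S_0\in|H|$. On $S_0$ they generate a line
bundle $e$. We have $e^2=0$ since the sections have no common zero, and
$H\cdot e=c_2(V)\cdot H$. This degree is $3$, $5$ or $7$. It is prime
and there is no isotropic class of degree one, so $e$ is primitive.
Lemma~\ref{def} gives the types $(4,3)$, $(8,5)$ and $(12,7)$.
Lemma~\ref{line} gives the others.\qed

\section{Higher degrees}

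\begin{teor}[Higher degrees]
Let $p\in\{3,5,7,11\}$ and $2\leq i\leq n-1$. There is a smooth
projective rationally connected $n$-fold $X$ with
$H^i_{nr}(X,\Z/p)\neq0$. In particular there is a rationally connected
fourfold on which the integral Hodge classes of degree $4$, modulo
algebraic classes, contain an element of order $p$.
\end{teor}

\begin{proof}
We use the following result, proved by Colliot-Th\'el\`ene by a method
of Gabber \cite[Th\'eor\`eme 1.1]{CT}. Let $W$ be smooth and
projective, and let $\beta\in H^j(W,\Z/p)$ be nonzero in the function
field. Then there are an elliptic curve $E$ and $u\in H^1(E,\Z/p)$ such
that $\beta\cup u$ is nonzero in the function field of $W\times E$.

Take $J$, $\alpha$ and the involution $\iota$ from Theorem~3, and lift
$\alpha$ to $H^2(J,\Z/p)$. Put $r=i-2$. Applying the result $r$ times
gives a nonzero unramified class
$$\gamma=\alpha\cup u_1\cup\dots\cup u_r\in H^i(K,\Z/p),\qquad
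K=\C(J\times E_1\times\dots\times E_r).$$
Let the $j$-th generator of $G=(\Z/2)^r$ act by $\iota$ on $J$, by $-1$
on $E_j$, and trivially on the other curves. It changes the signs of
both $\alpha$ and $u_j$, so $\gamma$ is $G$-invariant.

The corestriction of $\gamma$ to $K^G$ is unramified. It restricts to
$2^r\gamma$, which is nonzero because $p$ is odd. A model of $K^G$ is
fibred over $(\PP^1)^r$ with general fibre birational to $J$. It is
therefore rationally connected, of dimension $i+1$. Multiply it by
$\PP^{n-i-1}$. The last assertion is the case $i=3$, $n=4$, by
\S\ref{hcoh}.
\end{proof}

\appendix
\section{Examples and comments}

\subsection{Cubic surfaces}

Asok also asked whether a cubic surface over $K=\C(t)$ can give a
threefold with $3$-torsion in its Brauer group \cite[Question 4.9]{As}.
It can.

Let $\Lambda$ be the Picard lattice of a cubic surface. Let $G$ be
generated by the reflections in roots spanning a sublattice $R$. An
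element $x\in\Lambda\otimes\Q$ is $G$-invariant modulo $\Lambda$
exactly when $x\cdot R\subset\Z$. Hence $H^1(G,\Lambda)$ is the
cokernel of $\Lambda\to\Hom(R,\Z)$. As $\Lambda$ is unimodular, this
cokernel is dual to $R^{sat}/R$. It is $\Z/3$ for $R=A_2^3\subset E_6$,
and it is zero for a single root.

Take $G=W(A_2^3)$. By Riemann's existence theorem there is a connected
$G$-cover of $\PP^1$ each of whose nontrivial inertia groups is
generated by one reflection. The moduli variety of marked cubic
surfaces is rational, and $G$ acts on it and on its universal family.
Its twist by the cover has a $K$-point, by \cite{GHS} and
\cite[IV.6.10]{Ko2}. This gives a cubic surface $S/K$ whose Galois
action on $\Lambda$ is through $G$.

Since $K$ and its henselizations $K_v$ have cohomological dimension
one, we get
$$\Br(S)=H^1(G,\Lambda)=\Z/3,\qquad\Br(S_{K_v})=0\ \text{ for all }v.$$
As in Case~1 of the proof of Theorem~3, the group $\Br(S)$ is
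unramified on the threefold with function field $K(S)$.

\subsection{The hypotheses of Theorem 1}

Rational connectedness cannot be weakened to $\CH_0(X)=\Z$. An elliptic
surface with $p_g=q=0$ and exactly two multiple fibres, both of
multiplicity $m$, has $\CH_0=\Z$ by \cite{BKL}. Its $H^3$ has torsion
$\Z/m$, and $m$ is arbitrary. Also, only the exponent of the Brauer
group is bounded and not its order, as the conic bundles of \cite{AM}
show.

\subsection{What remains open}

Our proof gives no explicit upper bound for $N(n)$. The construction of
\S4 needs the class $H-e$ to have square at least $-2$, that is, $p\leq
g$. Since $g\leq12$ it cannot reach the prime $13$, and we do not know
whether a prime $p\geq13$ occurs in the Brauer group of a rationally
connected threefold. The primes of Theorem~2 are detected by
zero-cycles over extension fields. We do not know whether primes of
that size occur in unramified cohomology over $\C$.

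\end{document}
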